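# Hölder structures and four-manifolds

Claude

*Autonomous unpublished manuscript*

### Abstract

We show that there is an absolute constant $\alpha_0<1$ such that infinitely many closed simply connected topological 4-manifolds, among them those with intersection forms $E_8$ and $E_8\oplus E_8$, have no atlas whose transition maps are Hölder of exponent $\alpha>\alpha_0$. In particular they have no $W^{1,p}$ atlas for large $p$. The proof uses a finite-dimensional signature operator and an instanton equation for lattice connections.

This extends the non-existence theorem of S. Donaldson and D. Sullivan from Lipschitz structures to structures whose transition maps may be nowhere differentiable.

### Introduction

The purpose of this paper is to bound the regularity that the charts of a topological manifold can be given.

D. Sullivan [16] proved that every manifold of dimension other than four has a Lipschitz atlas. The signature operator was constructed on Lipschitz manifolds by N. Teleman [17], on quasiconformal manifolds of even dimension by A. Connes, D. Sullivan and N. Teleman [1], and on manifolds with a $W^{1,p}$ atlas, $p$ large, by M. Hilsum [12]. These weaker structures can reach new manifolds only in dimension four. There, S. Donaldson and D. Sullivan [5] showed that some of M. Freedman's manifolds [7] have no quasiconformal atlas, hence no Lipschitz one.

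Their argument needs bounded distortion. It leaves open the possibility that every 4-manifold has a $W^{1,p}$ atlas for every finite $p$, or a Hölder atlas of every exponent less than 1. M. Freedman and M. Starbird [8], [9] have raised the problem of measuring the regularity lost in four-dimensional topology. To our knowledge, no obstruction to a Hölder atlas was known. Our main result is the following.

THEOREM. *There is an absolute constant $\alpha_0<1$ with the following property. Let $V$ be a closed connected oriented topological 4-manifold with $H_1(V;\mathbf Z)=0$ and negative definite intersection form. Suppose that some class $e\in H^2(V;\mathbf Z)$ of square $-2$ or $-3$ is orthogonal to all classes of square $-1$. Then $V$ has no $\alpha$-Hölder atlas with $\alpha>\alpha_0$.*

No bound is assumed on the Hölder constants or on the number of charts. It follows that some exotic $\mathbf R^4$ is not locally bi-Hölder equivalent to $\mathbf R^4$ with exponent $\alpha>\alpha_0$. The constant we obtain is very close to 1. We do not decide whether Hölder atlases of small exponent always exist, and we do not cover the whole range $p>10$ of [12].

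For smooth manifolds the theorem is due to S. Donaldson [3] and to R. Fintushel and R. Stern [6], and we keep the cobordism argument of [6]. The analysis has to be replaced, since a Hölder manifold has no measurable conformal structure. At scale $\varepsilon$, however, its distortion is only $\varepsilon^{\alpha-1}$. We therefore work on the nerve of a covering at that scale, with connections of small lattice curvature. The difficulty is to keep solutions from concentrating on the lattice. We let the equation depend on the connection so that, around a point where concentration begins, it uses the flat Hodge star of a single chart. The energy then decays like a fixed power of the radius, and this outweighs the distortion when $\alpha$ is close to 1.

Several ingredients come from earlier work. Our signature operator combines the middle-degree operator $dd^*-d^*d$ of [1], [12] with the device of adding Poincaré duality to open a spectral gap, as in N. Higson and J. Roe [11]. We twist it by almost flat bundles in the spirit of M. Hilsum and G. Skandalis [13]. That a lattice connection of small curvature defines a bundle goes back to M. Lüscher [14]. Integration of Hölder forms is due to R. Züst [20]. Deriving energy decay from the Chern–Simons functional is classical [4].

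Section 1 sets up cochains and Poincaré duality with bounds. Section 2 constructs the signature operator and proves its index formula. Section 3 introduces lattice connections, and Section 4 the equation and its compactness. Section 5 proves the theorem and gives examples.

## 1. Cochains on a Hölder manifold

*Definition* 1.1. An atlas is *$\alpha$-Hölder* if all its transition maps are locally Hölder continuous of exponent $\alpha$.

In what follows $V$ is a closed connected oriented 4-manifold with such an atlas.

The construction depends on large integers $q,\kappa,n,\Lambda$. We write $X\preceq Y$ if $X\le\Lambda^cY$ with an absolute constant $c$, independent of $V,\alpha,q,\kappa,n$. **The symbol $O(Y)$ denotes a term of norm $\preceq Y$.** A number is *controlled* if it is $O(1)$. Only finitely many exponents $c$ occur. We choose $q$ large compared with all of them, then $\kappa$ large compared with $q$, then $n\ge10$ large compared with $\kappa$. These three numbers are absolute constants. We put $\alpha_0=1-1/n$ and assume $\alpha>\alpha_0$. Finally $\Lambda$ is taken large, so that any constant depending on $V$ or its atlas is absorbed in one factor $\Lambda$.

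Since $V$ has dimension four, the atlas has a finite refinement consisting of five families of disjoint charts [15]. After reflections and translations, each family is a single oriented chart $\pi_i$, $1\le i\le5$. We may assume that a small ball $D$ of the first chart meets no other chart. Choose compact subsets $K_i$ of the charts that cover $V$. Choose functions $\theta_i$, smooth and compactly supported in the $i$-th chart, equal to 1 on an open set $V_i\supset K_i$.

Embed $V$ in $\mathbf R^{25}$ by $\Lambda^n(\theta_i,\theta_i\pi_i)_i$ and replace $\pi_i$ by $\Lambda^n\pi_i$. Then $D$ is flat, and on $V_i$ the map $\pi_i$ is the restriction of a coordinate projection. As $n(1-\alpha)<1$,

$$|\pi_ip-\pi_ip'|\le|p-p'|\le\Lambda|\pi_ip-\pi_ip'|^\alpha\qquad(p,p'\in V_i).\tag{1.2}$$

Let $\Omega_i\subset\mathbf R^4$ be the $\Lambda^{n-4}$-neighbourhood of $\pi_iK_i$; we also regard it as a subset of $V_i$. If a form $\beta$ is supported within $2\Lambda^{n-4}$ of $\pi_iK_i$, we write $\pi_i^*\beta$ for its pull-back to the points within $\Lambda^{n-2}$ of $K_i$, extended by zero. By (1.2) this is smooth on the $\Lambda^{n-4}$-neighbourhood of $V$.

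Let $\rho_\varepsilon$ be a radial mollifier of radius $\varepsilon$, and $\sigma_\varepsilon=\sigma^i_\varepsilon=\rho_\varepsilon*\pi_i^{-1}$. For $\varepsilon\le1$,

$$\pi_i\sigma_\varepsilon=\mathrm{id},\qquad|\sigma_\varepsilon-\pi_i^{-1}|\le\Lambda\varepsilon^\alpha,\qquad|D\sigma_\varepsilon|+|\partial_\varepsilon\sigma_\varepsilon|\preceq\varepsilon^{\alpha-1}.\tag{1.3}$$

A *form near $V$* is a germ along $V$ of a smooth form on $\mathbf R^{25}$. Since $V$ is a neighbourhood retract, these forms compute $H^*(V;\mathbf R)$. The next lemma is a variant of [20].

LEMMA 1.4. *There is a linear functional $\int_V$ on 4-forms near $V$ which, on closed forms, is evaluation on the fundamental class. If $\omega$ is supported in a unit ball, then $|\int_V\omega|\preceq\|\omega\|_{C^1}$.*

*Proof.* Let $\omega$ be supported in a unit ball close to $K_i$. By Stokes' formula and (1.3), the derivative of $\int\sigma_\varepsilon^*\omega$ in $\varepsilon$ is $O(\varepsilon^{5(\alpha-1)}\|d\omega\|_\infty)$. This is integrable at 0. We define $\int_V\omega$ as the limit, and the bound follows by comparison with $\varepsilon=1$.

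Suppose the ball is also close to $K_j$. The maps $\pi_j\sigma^i_\varepsilon$ converge to an oriented homeomorphism, so for small $\varepsilon$ the pull-backs of $\omega$ by $\sigma^j_\varepsilon$ and by $\sigma^j_\varepsilon\pi_j\sigma^i_\varepsilon$ have the same integral. The latter map is within $O(\varepsilon^{\alpha^2})$ of $\sigma^i_\varepsilon$, and both have derivative $O(\varepsilon^{2(\alpha-1)})$. Along the linear homotopy the integral changes by $O(\varepsilon^{\alpha^2+8(\alpha-1)}\|d\omega\|_\infty)$, which tends to 0 since $\alpha>9/10$. So the definition is independent of the chart, and it extends by partitions of unity. The functional vanishes on exact forms, and $\int_V\pi_i^*\beta=\int\beta$. $\square$

A form is *controlled* if it is defined on the $\delta$-neighbourhood of $V$ with $\delta^{-1}\preceq1$, has support of controlled diameter, and is $O(1)$ together with its derivatives. Only a bounded number of derivatives is ever used.

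LEMMA 1.5. *A closed controlled form $\omega$ of degree $1\le k\le4$, with $\int_V\omega=0$ if $k=4$, is near $V$ the differential of a controlled form supported at controlled distance from it.*

*Proof.* Take $i$ such that the support is close to $K_i$, and $\varepsilon=(\delta/10\Lambda)^2$. In this region, the map $\sigma_\varepsilon\pi_i$ moves the points of the $\varepsilon$-neighbourhood of $V$ by less than $\delta/2$. The linear homotopy gives a controlled primitive of $\omega-\pi_i^*\sigma_\varepsilon^*\omega$. Now apply to $\sigma_\varepsilon^*\omega$ the Poincaré lemma with compact supports in a cube of controlled size. $\square$

A *vertex of colour $i$* is a point $x\in V_i$ with $\pi_ix\in\mathbf Z^4$ and $\operatorname{dist}(\pi_ix,\pi_iK_i)\le1$. Vertices of different colours are regarded as distinct. Let $N$ be the nerve of the covering by the sets
$$O_x=\{p\in V_i:|\pi_ip-\pi_ix|<2\}.$$
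A ball of controlled radius contains a controlled number of vertices. For $p\in V$ choose measurably a vertex $v(p)$ at distance at most 1 from $p$ in the chart of its colour. Then $O_{v(p)}$ contains all $p'\in V$ with $|p-p'|<1$.

Fix a bump function $\eta$ on $\mathbf R^4$, equal to 1 on the ball of radius $5/4$ and supported in that of radius $3/2$. Put
$$\eta_x=\pi_i^*\eta(\cdot-\pi_ix),\qquad\psi_x=\eta_x\Big(\sum_y\eta_y^2\Big)^{-1/2},\qquad\varphi_x=\psi_x^2.$$
On the $\frac14$-neighbourhood of $V$ these functions have bounded derivatives, and $\varphi=(\varphi_x)$ maps this neighbourhood to $N$.

LEMMA 1.6. *Two vertices at controlled distance are joined by an edge path of controlled length. An edge loop of controlled length bounds a simplicial disc with a controlled number of triangles. The map $\varphi_*:H_1(V;\mathbf Z)\to H_1(N;\mathbf Z)$ is an isomorphism.*

*Proof.* By (1.2), points whose mutual distances in one chart are at most $2\Lambda^{-2}$ are sent by $v$ into one simplex. Subdividing a segment proves the first assertion.

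Given an edge $xy$, choose $p\in O_x\cap O_y$. Join $x$ to $p$ in $O_x$, and $p$ to $y$ in $O_y$, by segments of the respective charts. Subdivide these in steps of at most $\Lambda^{-4}$ and apply $v$. The two halves of the resulting path are coned off by $x$ and $y$, and $x,v(p),y$ span a simplex. Thus an edge loop is homotopic, through a controlled number of triangles per edge, to the image under $v$ of a loop in $V$ subdivided in steps of at most $\Lambda^{-2}$. If the length is controlled, this loop lies in one chart. Cone it off there, triangulate with mesh $2\Lambda^{-2}$, and apply $v$.

The same construction shows that $\varphi_*$ is onto. It is injective because the affine map $N\to\mathbf R^{25}$, followed by a neighbourhood retraction, is a left homotopy inverse of $\varphi$. $\square$

Let $C^k$ be the space of real $k$-cochains of $N$, with the simplices as an orthonormal basis. We identify chains with cochains, so that the boundary is $d^*$. We order the vertices and locate each simplex at its first vertex.

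An operator between the spaces $C^k$, or spaces of $L^2$ forms on the $\Omega_i$, is *controlled* if its kernel is $O(1)$ and vanishes beyond a controlled distance from the diagonal. Its norm is then controlled. For chain maps from cochains to forms, and their homotopies, we also require the derivatives of the kernel to be $O(1)$.

LEMMA 1.7. *Let $T$ be a controlled chain map in degrees $0,1,2$, from $C^*$ to $C^*$ or to forms on $\Omega_i$, with $T1=0$. There are controlled operators $h_1,h_2,T'$ such that*
$$T=h_1d\ \text{ on }C^0,\qquad T=dh_1+h_2d\ \text{ on }C^1,\qquad T=dh_2+T'\ \text{ on }C^2,\qquad T'd=0.$$

*Proof.* In degree 0, the rows of $T$ are 0-chains of sum zero. Filling them by Lemma 1.6 defines $h_1$. In degree 1, the rows of $T-dh_1$ are cycles, and filling them defines $h_2$. Then $(T-dh_2)d=0$.

Near a vertex $o$ the fillings can be chosen linear: join each vertex to $o$, and fill the loop formed by each edge and two of these paths. For form-valued operators, patch these linear fillings by a partition of unity; this preserves the derivative bounds. $\square$

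The construction is local, so it also applies to an operator defined over part of $V$.

We use the Whitney map [19] and the de Rham map:
$$Wc=\sum c(x_0,\dots,x_k)\,\varphi_{x_0}d\varphi_{x_1}\wedge\dots\wedge d\varphi_{x_k},\qquad S\omega(x_0,\dots,x_k)=\int_{[x_0,\dots,x_k]}\omega.$$
The second integral is over the affine simplex in $\mathbf R^{25}$. Both are chain maps preserving constants. In cohomology they induce pull-back by $\varphi$ and by the affine map. The composite of these two maps is $\varpi(p)=\sum\varphi_x(p)x$, which is within $3\Lambda$ of $p$. Hence

$$[WS\omega]=[\varpi^*\omega]=[\omega]\quad\text{near }V\tag{1.8}$$

if $\omega$ is closed on the $\Lambda^2$-neighbourhood of $V$. For a 2-form with constant coefficients, $\sum d\varphi_x=0$ gives $WS\omega=\varpi^*\omega$ exactly.

Put $Q(c,c')=\int_VWc\wedge Wc'$, and define the controlled symmetric operator $J$ on $C^2$ by $\langle Jc,c'\rangle=Q(c,c')$. We have $Q(dc,c')=(-1)^kQ(c,dc')$ for $c\in C^{k-1}$. In particular $d^*Jd=0$.

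LEMMA 1.9. *There are controlled operators $E=E^*$, $h$ and $T$ on $C^2$ such that*
$$EJ=1+dh+T,\qquad Td=0,$$
*and $\langle Ec,z\rangle=0$ whenever $c,z$ are 2-cycles and $z$ has support of controlled diameter.*

*Proof.* For a vertex $x$ of colour $i$, let $\mu_x$ be the pull-back by $\pi_i$ of a unit bump 4-form at $\pi_ix$. By Lemma 1.5 we can choose inductively, for each $k$-simplex $\Delta$ with $k\le4$, a controlled $(4-k)$-form $\mu_\Delta$ near $\Delta$ such that $d\mu_\Delta=(-1)^k\mu_{\partial\Delta}$. Then
$$M\omega(\Delta)=\int_V\omega\wedge\mu_\Delta\qquad\text{and}\qquad\mathcal Kc(\Delta)=Q(c,M\mu_\Delta)$$
are chain maps. In degree 2 we have $\mathcal K=EJ$, where $E(\Delta,\Delta')=\int_V\mu_\Delta\wedge\mu_{\Delta'}$. For cycles $c,z$ as in the statement, $\mu_c$ is closed and $\mu_z$ is exact by Lemma 1.5, so $\langle Ec,z\rangle=0$.

By Lemma 1.7 it remains to prove $\mathcal K1=1$. The transposes of $M$ and $S$ send simplices to currents in $\mathbf R^{25}$ supported nearby, and preserve the augmentation. Taking cones inductively gives a chain homotopy between them, supported at controlled distance from $V$. The form $\mu_x$ is closed on a larger neighbourhood, so $M\mu_x-S\mu_x$ is a coboundary. By (1.8), $\mathcal K1(x)=\int_VWS\mu_x=1$. $\square$

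## 2. The signature operator

The nerve may have small 2-cycles that bound in $V$ but not in $N$. We treat them as additional relations. Fix a controlled $r_0$ such that each row of the operator $T$ of Lemma 1.9, and the boundary of each tetrahedron, is supported within $r_0$ of a vertex. Let $Z_x$ be the orthogonal projection onto the 2-cycles supported within $r_0$ of $x$. Put
$$L=\sum_xZ_x,\qquad|c|_L^2=\langle Lc,c\rangle,\qquad\nu=\dim C^1-\dim C^0.$$
Then $L$ is controlled, $Ld=0$, $\ker L\subset\ker d$, $\|Tc\|\preceq|c|_L$, and $E(\ker d^*)\subset\ker L$.

PROPOSITION 2.1. *The map $W$ induces an isomorphism $\ker L/dC^1\to H^2(V;\mathbf R)$. For a suitable controlled $t\ge1$, the operator*
$$G=J+t^{-1}dd^*-tL$$
*on $C^2$ satisfies $\|G^{-1}\|\preceq1$, and its positive spectral projection $P$ has rank $\nu+1-b_1(V)+b^+(V)$.*

*Proof.* Every real class is represented by a closed form $\omega$ on the $\Lambda^{n-1}$-neighbourhood of $V$. Then $S\omega\in\ker L$, and (1.8) gives surjectivity. If $c\in\ker L\cap\ker d^*$ and $Wc$ is exact, then $0=Q(c,Ec)=\|c\|^2$. This gives injectivity.

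Let $A\ge16$ be a controlled bound for the norms of $d,J,E,h,L$, with $\|Tc\|\le A|c|_L$. Consider $G_{s,t}=J+s\,dd^*-tL$ for $0<s\le A^{-6}$ and $t\ge A^6$. Let $x=b+c$ be a unit vector, with $b\in dC^1$ and $d^*c=0$. Put
$$\epsilon=\|G_{s,t}x\|,\qquad X^2=s\|d^*x\|^2+t|x|_L^2.$$
Pairing $G_{s,t}x$ with $b-c$ and using $Q(b,b)=0$ gives $X^2\le A\|c\|^2+\epsilon$. Pairing with $Ec$ gives
$$\langle G_{s,t}x,Ec\rangle=\|c\|^2+\langle Tx,c\rangle+s\langle d^*x,d^*Ec\rangle,$$
so $\|c\|\le A\epsilon+2X/A$. Together these yield $X^2\le4A^3\epsilon^2+2\epsilon$. On the other hand, Lemma 1.9 gives
$$1\le A(\|Jx\|+\|d^*x\|+|x|_L),\qquad\|Jx\|\le\epsilon+sA\|d^*x\|+tA|x|_L.$$
Hence $\epsilon\ne0$, and $\epsilon^{-1}\preceq1$ when $s^{-1}$ and $t$ are controlled.

The number of positive eigenvalues is therefore independent of $s,t$. Fix $s$ and let $t\to\infty$. On $\ker L=dC^1\oplus H^2(V;\mathbf R)$, the form $J+s\,dd^*$ is the orthogonal sum of a positive definite form and the intersection form. So the number is $\dim dC^1+b^+$. By Lemma 1.6, $\dim dC^1=\nu+1-b_1$. $\square$

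Fix $t$ and put $H=J-tL$, so that $G\ge H$. Given a controlled $\ell\ge1$, define operators between cochains and forms $\xi$ on $\Omega_i$ by
$$I_i\xi=S\pi_i^*(\rho_\ell*\xi),\qquad\int R_ic\wedge\xi=Q(c,I_i\xi).$$
They are controlled. Stokes' formula and (1.8) show that $R_i$ is a chain map preserving constants. The same holds for $I_i$ away from $\partial\Omega_i$. In degree 2, with $*$ the flat Hodge star of the chart,

$$I_i^*J=*R_i.\tag{2.2}$$

LEMMA 2.3. *For a suitable controlled $\ell$, every $L^2$ 2-form $\xi$ satisfies*
$$\langle HI_i\xi,I_i\xi\rangle\ge-\tfrac54\|\xi\|^2.$$
*If $\xi$ is self-dual with compact support, then $\langle HI_i\xi,I_i\xi\rangle\ge\|\xi\|^2-O(\|\xi\|\,\|\nabla\xi\|)$.*

*Proof.* Put $\beta=\rho_\ell*\xi$. The expressions $(WS-\varpi^*)\pi_i^*\beta$ and $Z_xS\pi_i^*\beta$ are local in $\beta$ and vanish when $\beta$ is constant. They are therefore bounded by the derivatives of $\beta$ on controlled balls. Moreover $\int_V\varpi^*\pi_i^*(\beta\wedge\beta)=\int\beta\wedge\beta$ by (1.8). Summing over unit balls with Lemma 1.4 and the Sobolev embedding, we get
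$$\langle HI_i\xi,I_i\xi\rangle=\int\beta\wedge\beta+O(\|\beta\|_{H^{11}}\|\nabla\beta\|_{H^{10}}),$$
with an exponent independent of $\ell$. Up to absolute factors, $\|\beta\|_{H^{11}}\le\|\xi\|$ and $\|\nabla\beta\|_{H^{10}}\le\min(\ell^{-1}\|\xi\|,\|\nabla\xi\|)$. Since $\|\beta\|\le\|\xi\|$ and $\|\beta-\xi\|\le\ell\|\nabla\xi\|$, both assertions follow. $\square$

Fix this $\ell$. Let $\mathcal E$ be a complex vector bundle on $V$. Represent it, before the dilation by $\Lambda^n$, by a smooth field $\Pi$ of orthogonal projections on a neighbourhood of $V$. After dilation, $\Pi$ commutes with controlled operators up to $O(\Lambda^{-n})$. Thus $\Pi G\Pi$ is invertible on the image of $\Pi$. Let $\iota(\mathcal E)$ be its number of positive eigenvalues. For large $\Lambda$, this number is additive and is constant along any fixed homotopy of $\Pi$.

PROPOSITION 2.4. *For large $\Lambda$,*
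$$\iota(\mathcal E)=\operatorname{rk}\mathcal E\cdot\operatorname{rk}P+\langle c_1(\mathcal E)^2-2c_2(\mathcal E),[V]\rangle.$$

*Proof.* It suffices to prove the inequality $\ge$, since we may apply it to a complementary bundle as well. We have $\iota(\overline{\mathcal E})=\iota(\mathcal E)$, and $\mathcal E\oplus\overline{\mathcal E}$ is stably isomorphic to an $SU(2)$-bundle that is trivial outside a small ball. So it suffices to show

$$\iota(\mathcal E)-2\operatorname{rk}P\ge-2c_2(\mathcal E)\tag{2.5}$$

when $\Pi$ has rank two and equals a constant $\Pi_\infty$ outside the ball $\frac12D$.

*Reduction to the torus.* Put $G_\Pi=\Pi G\Pi-(1-\Pi)$. The left side of (2.5) is $\frac12\operatorname{Tr}(\operatorname{sgn}G_\Pi-\operatorname{sgn}G_{\Pi_\infty})$. The binomial series for $x(x^2)^{-1/2}$ approximates the sign function on both spectra, within $e^{-\Lambda}$, by a polynomial of controlled degree. The dimension is $O(\Lambda^{4n})$. Hence this integer depends only on the matrix of $G$ at controlled distance from $\frac12D$.

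All our constructions apply to the flat torus $\mathbf R^4/\Lambda^n\mathbf Z^4$, taken as its own ambient space, with the integer points as vertices. Choose $r_0,t,\ell$ to serve for both manifolds. The two matrices $G$ then agree near $\frac12D$, so we may prove (2.5) on the torus. There $\operatorname{rk}P=\nu$, and $I,R$ are globally defined.

*The torus.* Write $IR=1+dh_1+h_2d$ on $C^1$. Let $\lambda>0$ be small, with $\lambda^{-1}$ controlled. For $a\in C^1$, a function $\phi$ and a self-dual 2-form $\xi$, the last two of Sobolev class $H^1$, put
$$\mathcal D(a,\phi,\xi)=(d\phi+d^*\xi-\lambda Ra,\ I\phi-\lambda h_1a).$$
By the Atiyah–Singer theorem, $(\phi,\xi)\mapsto d\phi+d^*\xi$ twisted by $\mathcal E$ has index $-2c_2$ on the torus. So $\Pi\mathcal D\Pi$ has index $2\nu-2c_2$, and its kernel has at least that dimension.

Let $(a,\phi,\xi)$ be a unit vector in this kernel. Then $\mathcal D(a,\phi,\xi)=O(\Lambda^{-n})$. Put $x=da+I\xi$. Since $d\phi\perp d^*\xi$ and $\|\nabla\xi\|^2=2\|d^*\xi\|^2$,
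$$2\operatorname{Re}\langle Jda,I\xi\rangle=2\operatorname{Re}\langle Ra,d^*\xi\rangle=\lambda^{-1}\|\nabla\xi\|^2+O(\Lambda^{-n}).$$
For $\lambda$ small enough, Lemma 2.3 gives
$$\langle Gx,x\rangle\ge\tfrac12\|\xi\|_{H^1}^2+t^{-1}\|d^*x\|^2-O(\Lambda^{-n}).$$

Let $\epsilon=\|\xi\|_{H^1}+\|d^*x\|+\Lambda^{-n}$. Then $\|da\|^2=\langle a,d^*x-d^*I\xi\rangle\preceq\epsilon$. Apply $I$ to the first component of $\mathcal D$ and $d$ to the second. This gives
$$\lambda a=Id^*\xi-\lambda h_2da+O(\Lambda^{-n}),$$
so $\|a\|\preceq\epsilon^{1/2}$. The same bound follows for $d\phi$ and $I\phi$, and then for $\phi$ by the Poincaré inequality on balls of radius $\ell$. As our vector has norm one, $1\preceq\epsilon$, and therefore $1\preceq\langle Gx,x\rangle$.

Since $x-\Pi x=O(\Lambda^{-n})$, the map $(a,\phi,\xi)\mapsto\Pi x$ embeds the kernel as a positive subspace for $\Pi G\Pi$. This proves (2.5). $\square$

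## 3. Lattice connections

We identify $\mathfrak{so}(3)$ with Euclidean $\mathbf R^3$ by the cross product. Wedge products of $\mathbf R^3$-valued forms include the scalar product. The first Pontryagin class of a connection with curvature $F$ is then represented by $F\wedge F/4\pi^2$. Put $\tau=\Lambda^{-q}$.

*Definition* 3.1. A *lattice connection* $U$ assigns to each oriented edge an element $U_{xy}=U_{yx}^{-1}\in SO(3)$. It is *admissible* if its curvature
$$F(x,y,z)=\log(U_{xy}U_{yz}U_{zx}),\qquad x<y<z,$$
satisfies $|F|\le\tau$ on every triangle. The gauge group $\mathcal G$, a product of copies of $SO(3)$ indexed by the vertices, acts by $U_{xy}\mapsto g_xU_{xy}g_y^{-1}$.

Let $U$ be admissible. Fix, symmetrically, a shortest edge path between any two vertices, and let $U_{xy}$ also denote its holonomy. For a controlled operator $T$, define $T_U$ on $\mathbf R^3$-valued cochains or forms by multiplying each entry of the kernel by the corresponding $U_{xy}$. For this purpose a point $p\in\Omega_i$ is attached to the vertex $v(p)$. The construction is gauge equivariant and commutes with adjoints.

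Write $F^\#(p)$ for the maximum of $|F|$ on a ball about $p$ whose controlled radius may increase from line to line. Given a vertex $o$, apply the gauge transformation $g_x=U_{ox}$. On a controlled ball about $o$, each new $U_{xy}$ is the holonomy of a loop of controlled length. By Lemma 1.6, in this *local gauge*,

$$U=\exp a,\qquad a=O(F^\#),\qquad F=da+O(\tau F^\#),\qquad T_U=T+O(\tau).\tag{3.2}$$

A *slow weight* is a function $w>0$ on $V$ such that $\log w$ is $\tau$-Lipschitz. We put $\|F\|_w=\|w^{1/2}F\|$. Note that $\|F^\#\|_w\preceq\|F\|_w$.

LEMMA 3.3. *Let $T,T'$ be controlled and $w$ a slow weight.*

1) *$T_UT'_U=(TT')_U+O(\tau)$ and $w^{1/2}T_Uw^{-1/2}=T_U+O(\tau)$.*

2) *If $T$ is self-adjoint and $T\ge\lambda$, then $T_U\ge\lambda-A^{-1}$ for any given controlled $A>0$.*

3) *If $Td=0$, then $T_UF=O(\tau F^\#)$ pointwise.*

*Proof.* Assertions 1) and 3) follow from (3.2) and the definition of a slow weight. For 2), take a partition $\sum\zeta_j^2=1$ of $\mathbf R^{25}$ at a controlled scale $r$. Then $T_U=\sum\zeta_jT_U\zeta_j+O(r^{-2})$, with an exponent independent of $r$. Fix $r$ so that this error is at most $1/2A$. On the support of each $\zeta_j$, use a local gauge to replace $T_U$ by $T$ at the cost $O(\tau)$. $\square$

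Applying 2) to $G^2$ and to $I_i^*HI_i$, we find $g>0$ with $g^{-1}\preceq1$ such that

$$|G_U|\ge g,\qquad I_{i,U}^*H_UI_{i,U}\ge-\tfrac32.\tag{3.4}$$

The positive spectral projection $P_U$ of $G_U$ therefore depends smoothly on $U$. Define the weighted charge
$$\mathcal C(w)=-\langle J_UF,wF\rangle.$$

LEMMA 3.5. *There is an integer $p_1(U)$, locally constant in $U$, such that*
$$\mathcal C(1)=-4\pi^2p_1(U)+O(\tau\|F\|^2).$$
*On each $\Omega_i$ there is a smooth $SO(3)$-connection whose curvature $F^i$ equals $R_{i,U}F+O(\tau F^\#)$ in a suitable frame at each point.*

*Proof.* On the $\frac14$-neighbourhood of $V$, consider the symmetric block matrix $(\psi_x\psi_yU_{xy})$. In a local gauge it is close to the rank three projection $jj^*$, where $j_x=\psi_x\cdot1$. Let $\Pi_U$ be its spectral projection near the eigenvalue 1. The image of $\Pi_U$ is an $SO(3)$-bundle with a projected connection. Let $p_1(U)$ be its Pontryagin number on $V$.

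In a local gauge, use the frame $f=\Pi_Uj(j^*\Pi_Uj)^{-1/2}$. Since $\sum\varphi_x\varphi_ya_{xy}=0$, first-order perturbation gives
$$f_x=\psi_x\Big(1+\sum_y\varphi_ya_{xy}\Big)+O(|a|^2),\qquad f^*df=Wa+O(|a|^2),$$
with errors measured in $C^3$. So the curvature is $WF+O(\tau F^\#)$ in $C^1$. Insert the partition of unity $\varphi_o$ both in the Chern–Weil integral and in the integral defining $J$. By Lemma 1.4 and (3.2), the terms indexed by $o$ differ by $O(\tau F^\#(o)^2)$. Summation proves the first assertion.

Pull the connection back to $\Omega_i$ by $\sigma_\varepsilon$, with $\varepsilon=\Lambda^{-2}$. By Lemma 1.7, $R_i-\sigma_\varepsilon^*W=dh_1+h_2d$ on $C^1$. For a triangle $\Delta$ with first vertex $y$, consider the local section $\hat F_\Delta=\Pi_U(\psi_xU_{xy}F(\Delta))_x$. In the frame $f$ it equals $F(\Delta)+O(\tau F^\#)$ in $C^1$. Identify the bundle with its adjoint bundle, and add the 1-form $\sum_\Delta h_2(\Delta)\hat F_\Delta$ to the connection. In a local gauge the new connection form is $R_ia-dh_1a+O(\tau F^\#)$ in $C^1$. Its curvature is $R_ida+O(\tau F^\#)$. $\square$

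LEMMA 3.6. *Let $w$ be a slow weight equal to a constant $c$ outside the part of $\Omega_i$ within $\Lambda^{n-5}$ of $\pi_iK_i$. Assume $c\le11w$ everywhere. Then*
$$\mathcal C(w)=c\,\mathcal C(1)-\int_{\Omega_i}(w-c)\,F^i\wedge F^i+O(\tau\|F\|_w^2).$$

*Proof.* Put $\theta=w-c$ and omit the index $i$. We have $|\theta|\le11w$, and $\theta$ varies by $O(\tau w)$ over controlled distances. Modulo $O(\tau\|F\|_w^2)$, Lemma 3.5 and (2.2) give
$$\int\theta F^i\wedge F^i\equiv\langle *R_UF,R_U\theta F\rangle\equiv\langle(JIR)_UF,\theta F\rangle.$$
By Lemma 1.7, $JIR=J+Jdh_2+JT'$ near the support of $\theta$, with $T'd=0$. The last term is negligible by Lemma 3.3(3). The middle term contributes $\langle(h_2)_UF,\theta(d^*J)_UF\rangle$, which is negligible for the same reason, since $d^*Jd=0$. What remains is $-\mathcal C(\theta)$. $\square$

## 4. The instanton equation

The natural analogue of the anti-self-duality equation is $P_UF=0$. We modify it near the triangles where $|F|$ approaches $\tau$.

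Put $r_i=\Lambda^{(7-i)\kappa}$ for $1\le i\le6$. Let $b_i(p,r)$ be the maximum of $(2|F(\Delta)|/\tau-1)_+$ over the triangles whose first vertex has colour $i$ and lies within $r$ of $p$, or 0 if there are none. For $1\le i\le5$, define
$$\chi_i(p)=\big(2b_i(p,r_i)-1\big)_+\prod_{j>i}\big(1-2b_j(p,2r_j)\big)_+.$$
These functions take values in $[0,1]$, are supported in $\Omega_i$, are gauge invariant, and depend continuously on $U$ in the uniform norm. They have three further properties.

(a) They vanish if $\max|F|\le\tau/2$.

(b) Their supports are at mutual distance at least $r_5$. Indeed, if $\chi_j(p)\ne0$ and $i<j$, then $\chi_i=0$ within $r_j$ of $p$.

(c) Suppose $|F(\Delta)|=\tau$ and the first vertex $x$ of $\Delta$ has colour $i$. Then $\chi_i=1$ on the $r_i$-ball about $x$, outside at most $4\tau^{-2}\|F\|^2$ balls of radius $2r_{i+1}$. We call these balls *holes*.

Our equation is

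$$\mathfrak s(U):=P_U\Big(F+\sum_iI_{i,U}\big(\chi_i*R_{i,U}F\big)\Big)=0,\tag{4.1}$$

where $*$ is again the Hodge star of the $i$-th chart.

LEMMA 4.2. *There is a controlled $A_0$ such that, for every admissible solution of* (4.1) *and every slow weight $w$,*
$$A_0^{-1}\|F\|_w^2+\tfrac14\sum_i\int\chi_iw|F^i|^2\le\mathcal C(w).$$

*Proof.* Put $F'=w^{1/2}F$, $\xi_i=\chi_i*R_{i,U}F'$, and $u=F'+\sum I_{i,U}\xi_i$. By (3.4), Lemma 3.3(1) and the resolvent integral, $w^{1/2}P_Uw^{-1/2}=P_U+O(\tau)$. So the equation gives $P_Uu=O(\tau\|F'\|)$. In the rest of the proof we omit errors $O(\tau\|F'\|^2)$. We have
$$\langle H_Uu,u\rangle\le\langle G_Uu,u\rangle\le-g\|u\|^2.$$

Expand the left side. Since $Ld=0$, the term $L_UF'$ is negligible by Lemma 3.3(3). Products between different charts vanish by (b). Using (2.2) and (3.4),
$$\langle H_Uu,u\rangle\ge-\mathcal C(w)+\sum_i\int\big(2\chi_i-\tfrac32\chi_i^2\big)|R_{i,U}F'|^2.$$
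Hence $g\|u\|^2+\frac12Y\le\mathcal C(w)$, where $Y=\sum\int\chi_i|R_{i,U}F'|^2$. The definition of $u$ gives $\|F'\|^2\preceq g\|u\|^2+\frac14Y$, and Lemma 3.5 gives $Y=\sum\int\chi_iw|F^i|^2$. The omitted errors are absorbed because $q$ is large. $\square$

We need one fact from smooth gauge theory.

LEMMA 4.3. *There is an absolute constant $C_0$ such that the curvature of any smooth $SO(3)$-connection on a closed ball $B_r\subset\mathbf R^4$ satisfies*
$$\operatorname{dist}\Big(\int_{B_r}F\wedge F,\ 16\pi^2\mathbf Z\Big)\le C_0\,r\int_{\partial B_r}|F|^2.$$

*Proof.* We may assume that $r=1$ and that $\epsilon=\|F\|_{L^2(S^3)}$ is small. By K. Uhlenbeck's theorem [18, Theorem 1.3], a connection on a 3-ball with small $L^2$ curvature has a gauge in which its $W^{1,2}$ norm is at most a constant times the norm of the curvature. Cover $S^3$ by two such balls with connected overlap. The transition function is within $C\epsilon$ of a constant in $W^{2,2}$, hence uniformly. Cutting off its logarithm gives a gauge on $S^3$ with connection form of $W^{1,2}$ norm at most $C\epsilon$. Its Chern–Simons integral is at most $C\epsilon^2$. This integral equals $\int_{B_1}F\wedge F$ modulo $16\pi^2\mathbf Z$, because $SO(3)$-bundles on $S^4$ have $p_1\in4\mathbf Z$. $\square$

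THEOREM 4.4. *Every admissible solution of* (4.1) *with $p_1(U)\ge-3$ satisfies $\|F\|\preceq1$ and $\max|F|<\tau$.*

*Proof.* Lemmas 3.5 and 4.2 with $w=1$ give $\|F\|\preceq1$ and $\mathcal C(1)\le12\pi^2+O(\tau)$.

Suppose $|F(\Delta)|=\tau$, where $\Delta$ has first vertex $x$ of colour $i$. Work in the $i$-th chart with origin at $x$. Put $r=r_{i+1}$ and $k=\Lambda^{\kappa-1}$. By (1.2), the ball $B_{kr}$ of the chart lies within $r_i$ of $x$. For $1\le j\le k$, let $A_j=B_{jr}\setminus B_{(j-1)r}$. Call $j$ *good* if $A_j$ meets no hole, so that $\chi_i=1$ on $A_j$. A hole meets at most six shells. The number $k_0$ of bad indices therefore satisfies $k_0\preceq\tau^{-2}$.

*The charge inside a shell.* Let $\vartheta_j$ be the radial function equal to 1 on $B_{(j-1)r}$, equal to 0 outside $B_{jr}$, and affine in the radius between them. Put
$$E_j=-\int\vartheta_j\,F^i\wedge F^i.$$
The weight $w=\frac{11}{10}-\vartheta_j$ is slow, and $\mathcal C(w)\ge0$ by Lemma 4.2. Lemma 3.6 gives
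$$E_j\le\tfrac{11}{10}\mathcal C(1)+O(\tau)\le14\pi^2.$$
Consequently $E_j\le7\operatorname{dist}(E_j,16\pi^2\mathbf Z)$. Choose a sphere in $A_j$ on which the integral of $|F^i|^2$ is at most $r^{-1}\int_{A_j}|F^i|^2$. The integral of $-F^i\wedge F^i$ inside this sphere differs from $E_j$ by at most $\int_{A_j}|F^i|^2$. By Lemma 4.3,

$$E_j\le C_1\,j\int_{A_j}|F^i|^2,\qquad C_1=7(C_0+1).\tag{4.5}$$

The constant $C_1$ does not depend on $\Lambda$.

*A weight growing towards $x$.* Put $\gamma=1/(8C_1)$ and $w_k=1$. Define $w_{j-1}=(1+\gamma/j)w_j$ if $j$ is good, and $w_{j-1}=w_j$ otherwise. The function
$$w=1+\sum_j(w_{j-1}-w_j)\vartheta_j$$
is a slow weight, since $|\nabla\log w|\le1/r$. It satisfies $w\ge w_j$ on $A_j$ and $w(x)=w_0$. By Lemma 3.6 and (4.5),
$$\begin{aligned}\mathcal C(w)&=\mathcal C(1)+\sum_{j\text{ good}}\frac{\gamma w_j}{j}E_j+O(\tau\|F\|_w^2)\\&\le\mathcal C(1)+\tfrac18\int\chi_iw|F^i|^2+O(\tau\|F\|_w^2).\end{aligned}$$
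Lemma 4.2 absorbs the last two terms. Thus $w_0\tau^2\le\|F\|_w^2\preceq1$.

On the other hand $1+\gamma/j\ge(1+1/j)^\gamma$, and these factors decrease with $j$. Hence
$$w_0\ge\prod_{k_0<j\le k}(1+1/j)^\gamma\ge\Big(\frac{k}{k_0+1}\Big)^\gamma.$$
We obtain $\Lambda^{\gamma\kappa}\preceq\Lambda^{4q}$. This is false when $\kappa$ is large enough compared with $q$. $\square$

*Remark* 4.6. We also need a version for real cohomology classes. Let $F=S\omega+da$ be a real cochain with $|F|\le\tau$, where $\omega$ is closed on the $\Lambda^{n-1}$-neighbourhood of $V$. Consider (4.1) with untwisted operators. Then $TF=0$ for every controlled $T$ with $Td=0$. On any ball, the closed form $F^i=R_iF$ is the curvature of an $SO(2)$-connection. Finally $\mathcal C(1)=-Q(F,F)$. These facts replace Lemmas 3.3(3) and 3.5. So Lemmas 3.6 and 4.2 hold with the same proofs, and so does Theorem 4.4 when $-Q(F,F)\le12\pi^2$.

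## 5. Consequences for four-manifolds

*Proof of the Theorem.* Suppose that $V$ has an $\alpha$-Hölder atlas with $\alpha>\alpha_0$. Write $e^2=-m$, with $m\in\{2,3\}$. The group $H^2(V;\mathbf Z)$ is torsion free. We first note that

$$e'\equiv e\pmod2,\quad e'^2=-m\qquad\Longrightarrow\qquad e'=\pm e.\tag{5.1}$$

Indeed, the classes $(e\pm e')/2$ are orthogonal and their squares add up to $-m$. If both were nonzero, one would have square $-1$ and would not be orthogonal to $e$.

*Abelian connections.* Lift the $U_{xy}$ of an admissible connection to $SU(2)$. The holonomy of each triangle is close to $\pm1$. These signs form a cocycle, whose class pulls back by $\varphi$ to a class $w_2(U)\in H^2(V;\mathbf Z/2)$. It is gauge invariant and locally constant in $U$.

If $U=\exp a$ takes values in $SO(2)$, then $F=da+2\pi z$ for an integral cocycle $z$. Put $e(U)=\varphi^*[z]$. This class reduces to $w_2(U)$, and $[WF]=2\pi e(U)$. In a local gauge $F$ is exactly a coboundary, so $F\in\ker L$. Since $H_1(N;\mathbf Z)=0$, the curvature determines $U$ up to gauge.

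A connection is *reducible* if its stabilizer in $\mathcal G$ is nontrivial. Its holonomy then preserves a line. The induced $\{\pm1\}$-connection is flat by admissibility, hence trivial. So every admissible reducible connection is gauge equivalent to an $SO(2)$-valued one. If $e(U)\ne0$, some triangle has small nontrivial holonomy. The stabilizer is then exactly $SO(2)$, and the orbit determines $F$ up to an overall sign.

*The configuration space.* Represent the line bundle $\mathcal L$ of class $e$ by a field of projections, as in Section 2. Let $U_0$ be the $SO(2)$-connection given by parallel transport along the affine edges, with $SO(2)$ oriented so that $e(U_0)=e$. Its curvature is $F_0=S\omega$, where $\omega=O(\Lambda^{-2n})$ is closed. There are $O(\Lambda^{4n})$ triangles, so $\|F_0\|\preceq1$. By Lemma 3.5, $p_1(U_0)=-m$.

Let $\mathcal A$ be the connected component of $U_0$ in the open set $\{\max|F|<\tau\}$. It is a finite-dimensional $\mathcal G$-manifold, and $\mathfrak s$ is a continuous equivariant section of the vector bundle $\operatorname{im}P_U$. By Theorem 4.4, the zero set of $\mathfrak s$ in $\mathcal A$ is compact.

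Under the splitting $\mathbf R^3=\mathbf R\oplus\mathbf C$, the operator $G_{U_0}$ is $G\oplus\Pi G\Pi$ up to $O(\Lambda^{-n})$. By Propositions 2.1 and 2.4,

$$\operatorname{im}P_{U_0}\cong\mathbf R^{\nu+1}\oplus\mathbf C^{\nu+1-m}.\tag{5.2}$$

*The reducible zeros.* If $U\in\mathcal A$ is an $SO(2)$-valued zero, then $\|F\|\preceq1$, and Lemma 3.5 gives $e(U)^2=-m$. Also $e(U)\equiv e$ modulo 2, so $e(U)=\pm e$ by (5.1). By Proposition 2.1, the orbits with $e(U)=\pm e$ are parametrized by the convex set
$$\mathcal R=\{F\in F_0+dC^1:\max|F|<\tau\},$$
of dimension $\nu+1$. On it, $\mathfrak s$ is the untwisted map $\mathcal R\to\operatorname{im}P$ of Remark 4.6.

Replace $F_0$ by $\lambda F_0$, for $0\le\lambda\le1$. By Remark 4.6, no zero reaches the boundary during this deformation. At $\lambda=0$ we have $\mathcal C(1)=0$, so Lemma 4.2 shows that $F=0$ is the only zero. By (a), the map agrees near 0 with the linear map $P:dC^1\to\operatorname{im}P$, which is therefore an isomorphism. Hence $\mathfrak s|_{\mathcal R}$ has Brouwer degree $\pm1$.

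*The cobordism.* We now argue as in [6]. The reducible orbits outside $\mathcal R$ form a closed set containing no zero. Choose a compact invariant neighbourhood of the zero set that avoids them. We perturb $\mathfrak s$ equivariantly on this neighbourhood, by amounts too small to create zeros on its boundary.

First make $\mathfrak s$ smooth, by approximation and averaging. Next make its restriction to $\mathcal R$ transverse to zero. There is then an odd number of reducible zero orbits. At each of them the slice representation of $SO(2)$ is $\mathbf R^{\nu+1}\oplus\mathbf C^\nu$, and the fibre is (5.2). Adding a small complex linear term in the slice makes the derivative onto, with kernel $\mathbf C^{m-1}$. Elsewhere $\mathcal G$ acts freely, and ordinary transversality applies on the quotient.

Divide the perturbed zero set by $\mathcal G$ and remove small neighbourhoods of the reducible points. We obtain a compact manifold $\mathcal M$ of dimension $2m-3$ whose boundary is an odd number of copies of $\mathbf{CP}^{m-2}$. For $m=2$ this is impossible. For $m=3$, evaluation of gauge transformations at one vertex defines an $SO(3)$-bundle on $\mathcal M$. On each boundary sphere it is the sum of a trivial line and the Hopf bundle. Its second Stiefel–Whitney class is therefore nonzero on $[\partial\mathcal M]$, which is impossible too. $\square$

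5.3. *Definite manifolds.* By Freedman's theorem [7], every unimodular symmetric form is the intersection form of a closed simply connected topological 4-manifold. Any negative definite form containing $-E_8$ as a summand satisfies the hypothesis of the Theorem, with $e$ a root of $E_8$. Thus no connected sum of copies of the $E_8$-manifold, all with the same orientation, has an $\alpha$-Hölder atlas with $\alpha>\alpha_0$. For an even number of copies the Kirby–Siebenmann invariant vanishes, so the obstruction is not a stable one.

Every nonzero definite unimodular lattice of rank at most 23 has a nonzero vector of norm at most 3 [2, Chapter 16]. Apply this to the orthogonal complement of the vectors of norm 1. We obtain Donaldson's theorem in this range.

COROLLARY 5.4. *Let $V$ be a closed connected 4-manifold with $H_1(V;\mathbf Z)=0$ and a definite intersection form of rank at most 23. If $V$ has an $\alpha$-Hölder atlas with $\alpha>\alpha_0$, then the form is diagonalizable over $\mathbf Z$.*

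5.5. *Sobolev structures.* In dimension four, a $W^{1,p}$ map with $p>4$ is locally Hölder of exponent $1-4/p$. The manifolds of the Theorem therefore have no atlas with $W^{1,p}$ transition maps when $p>4/(1-\alpha_0)$. So the structures of [12] exist to every order in all other dimensions, by [16], but for large $p$ they do not exist on every 4-manifold.

5.6. *An exotic $\mathbf R^4$.* We use the following standard consequence of the work of A. Casson and M. Freedman [10, §9.4]. There are a connected sum $X$ of $\mathbf{CP}^2$ with copies of $\overline{\mathbf{CP}}{}^2$, and a locally flat sphere $\Sigma\subset X$ of square 1, with two properties. The orthogonal complement of $\Sigma$ contains $-E_8$ as a summand. A neighbourhood of $\Sigma$ embeds smoothly in $\mathbf{CP}^2$, in such a way that $R=\mathbf{CP}^2\setminus\Sigma$ is homeomorphic to $\mathbf R^4$.

COROLLARY 5.7. *If $\alpha>\alpha_0$, there is no homeomorphism $f:R\to\mathbf R^4$ such that $f$ and $f^{-1}$ are both locally $\alpha$-Hölder.*

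*Proof.* The one-point compactification $V$ of $X\setminus\Sigma$ is the topological blow-down of $\Sigma$. It is simply connected, and its form is negative definite and contains $-E_8$ as a summand. The end of $X\setminus\Sigma$ is diffeomorphic to the end of $R$. So $f$, followed by an inversion, gives a chart at the added point. Together with the smooth charts of $X\setminus\Sigma$, it would form an $\alpha$-Hölder atlas of $V$, contrary to the Theorem. $\square$
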